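\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\N}{\mathrm{N}}
\newcommand{\OO}{\mathfrak{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\half}{\tfrac12}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}{\overline}

\begin{document}

\title{Central values of cubic $L$-functions of prime conductor}
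\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{value-distribution, non-vanishing, cubic characters, large sieve, cubic Gauss sums}
\subjclass[2020]{11M06, 11R42, 11L05, 11N35}

\begin{abstract}
We study the central values of the $L$-functions of cubic characters of prime conductor, without assuming the Generalized Riemann Hypothesis. Over $\QQ$ we prove that these values have mean $\zeta(3/2)$, and that they are non-zero for $\gg X^{1-\eps}$ primes $p\le X$. Over $\QQ(\sqrt{-3})$ we prove that they are non-zero for a positive proportion of the primes $\pi\equiv1\pmod 9$. More precisely, the distribution of their logarithms is bounded below by a constant multiple of the Gaussian law predicted by Keating and Snaith. The main new tool is a large sieve inequality for cubic Dirichlet characters.
\end{abstract}

\maketitle

\section{INTRODUCTION}

The $L$-functions of cubic characters have been studied both to the right of the critical line and at the central point. Let $k=\QQ(\sqrt{-3})$, $\omega=e^{2\pi i/3}$ and $\OO=\ZZ[\omega]$, and let $\mathcal C$ be the set of square free $c\ne1$ in $\OO$ with $c\equiv1\pmod9$. For $c\in\mathcal C$ the cubic residue symbol $\chi_c=(\frac{\cdot}{c})_3$ is a primitive Hecke character, and
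\[
L_c(s):=\frac{\zeta_{k(c^{1/3})}(s)}{\zeta_k(s)}=L(s,\chi_c)L(s,\ov\chi_c).
\]
The following is proved in \cite{AH}.

\begin{thm}[\bf Akbary--Hamieh]
For fixed $\sigma>\frac12$, the values $\log L_c(\sigma)$, with $c\in\mathcal C$ ordered by norm, have an asymptotic distribution function with a smooth density.
\end{thm}

At $\sigma=\frac12$ the heuristics of Keating and Snaith \cite{KS} predict that $\log L_c(\frac12)/\sqrt{2\log\log\N c}$ is asymptotically standard normal. This would imply that $L_c(\frac12)\ne0$ for almost all $c$, which is open. Luo \cite{Luo} proved non-vanishing for infinitely many $c$. Over $\QQ$, Baier and Young \cite{BY} proved it for $\gg X^{6/7-\eps}$ cubic Dirichlet characters of conductor at most $X$ (see also \cite{Hong}). The first unconditional positive proportion was obtained in \cite{DDDS}.

\begin{thm}[\bf David--de Faveri--Dunn--Stucky]
The set of $c\in\mathcal C$ with $L(\frac12,\chi_c)\ne0$ has lower density at least $1/7$.
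\end{thm}

Characters of higher order are treated in \cite{CDD,DIPP}, and \cite{LW,McG} contain results towards the prediction of Keating and Snaith.

In the theorems above the conductor may be composite, and the primes form a negligible part of the family. For quadratic characters of prime conductor, Jutila \cite{Jut} proved non-vanishing infinitely often. Much later this was strengthened as follows \cite{BP}.

\begin{thm}[\bf Baluyot--Pratt]
We have $L(\frac12,(\frac{\cdot}{p}))\ne0$ for more than nine percent of the primes $p\equiv1\pmod8$.
\end{thm}

The cubic case has two further difficulties: the root number is a cubic Gauss sum at a prime, and the known large sieve inequalities are weaker. Gao and Zhao \cite{GZ1,GZ2} computed first moments over prime conductors under the Generalized Riemann Hypothesis (GRH). To our knowledge, it was not known unconditionally, over $\QQ$ or over $k$, that infinitely many of these central values are non-zero. In this paper we prove this in a quantitative form. All our results are unconditional.

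Fix a smooth function $W\ge0$ supported in $[1,2]$, with $\widehat W:=\int W>0$.

\begin{thm}\label{thmQ}
There is a constant $c_1>0$ such that
\begin{equation}\label{meanQ}
\sum_{p\equiv1\ (3)}\ \sum_{\substack{\chi\bmod p\\ \chi\text{ of order }3}}L(\half,\chi)(\log p)W\Big(\frac pX\Big)=\zeta(\tfrac32)\widehat WX+O\big(Xe^{-c_1\sqrt{\log X}}\big).
\end{equation}
Moreover, for large $X$ there are $\gg_\eps X^{1-\eps}$ primes $p\le X$, $p\equiv1\pmod3$, such that $L(\frac12,\chi)\ne0$ for both cubic characters $\chi$ modulo $p$.
\end{thm}

The cyclic cubic field $F_p$ of conductor $p$ satisfies $\zeta_{F_p}(\frac12)=\zeta(\frac12)|L(\frac12,\chi)|^2$. Hence we have the following.

\begin{cor}
We have $\zeta_{F_p}(\frac12)<0$ for $\gg_\eps X^{1-\eps}$ primes $p\le X$.
\end{cor}

Over $k$ we obtain a positive proportion, and also the size of the values. Let $\mathcal P$ be the set of primes in $\mathcal C$, let $\mathcal N(X)$ count those of norm at most $X$, and let $\Phi$ be the standard normal distribution function. We put $\log 0=-\infty$.

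\begin{thm}\label{thmk}
There is an absolute constant $c_0>0$ such that, for all $-\infty\le\alpha<\beta\le\infty$,
\[
\liminf_{X\to\infty}\frac1{\mathcal N(X)}\#\Big\{\pi\in\mathcal P:\ \N\pi\le X,\ \alpha<\frac{\log L_\pi(\frac12)}{\sqrt{2\log\log\N\pi}}<\beta\Big\}\ge c_0\big(\Phi(\beta)-\Phi(\alpha)\big).
\]
When $\beta=\infty$, the corresponding $\limsup$ is at most $1-\Phi(\alpha)$.
\end{thm}

Since $\zeta_k(\frac12)\neq0$, the case $(\alpha,\beta)=(-\infty,\infty)$ gives the cubic analogue of the theorem of Baluyot and Pratt.

\begin{cor}
For a positive proportion of $\pi\in\mathcal P$ we have $L(\frac12,\chi_\pi)\ne0$, and hence $\zeta_{k(\pi^{1/3})}(\frac12)\ne0$.
\end{cor}

Theorem \ref{thmQ} depends on the following inequality. Here $\sum'$ runs over $n\equiv1\pmod3$ in $\OO$ with $\N n$ square free. For $n\neq1$, the restrictions of these $\chi_n$ to $\ZZ$ are the primitive cubic Dirichlet characters of conductor prime to $3$.

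\begin{thm}\label{thmLS}
For $M,Q\ge1$ and complex numbers $\beta_n$,
\[
\sum_{1\le m\le M}\Big|\sideset{}{'}\sum_{\N n\le Q}\beta_n\chi_n(m)\Big|^2\ll_\eps(QM)^\eps\big(M+Q^{10/9}M^{1/3}\big)\sideset{}{'}\sum_{\N n\le Q}|\beta_n|^2 .
\]
\end{thm}

\begin{remarks}\quad
\begin{enumerate}[label=(\alph*)]
\item At $M=Q$, Theorem \ref{thmLS} replaces the exponent $3/2$ of \cite{BY} by $13/9$. Our argument needs some improvement at this point. We write the central value as a principal sum of length $Y$ plus a dual sum of length $X/Y$, and we can control the dual sum only when its length is below $X^{1/3}$. The exponent $3/2$ would restrict $Y$ to be below $X^{2/3}$, so the two ranges would fail to meet. The exponent $13/9$ allows $Y$ to approach $X^{9/13}$.

\item We have not computed $c_0$. The prediction of Keating and Snaith corresponds to $c_0=1$. We do not obtain a positive proportion in Theorem \ref{thmQ}.

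\item We do not use the zero-free half-plane of \cite{OAI}. Inserting it in Lemma \ref{small} would give a power saving in \eqref{meanQ}, since all the other error terms already save a power of $X$.
\end{enumerate}
\end{remarks}

We now describe the method. Theorem \ref{thmk} comes from comparing two mollified moments weighted by a short sum over primes. This follows the weighted central limit theorems of Bui, Evans, Lester and Pratt \cite{BELP} and the conditional lower bounds of Radziwi\l\l\ and Soundararajan \cite{RS}. We use the following criterion, in which $\cG$ is a standard normal variable.

\begin{lem}\label{criterion}
Let $U_X$ be complex and $P_X$ real random variables, and let $\kappa,C>0$. Suppose that for every complex polynomial $q$, as $X\to\infty$,
\[
\EE q(P_X)\to\EE q(\cG),\qquad \EE[U_Xq(P_X)]\to\kappa\,\EE q(\cG),\qquad \limsup\EE|U_Xq(P_X)|^2\le C\,\EE|q(\cG)|^2 .
\]
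Then $\liminf\mathbb P(|U_X|>\kappa/2,\ P_X\in I)\ge\frac{\kappa^2}{4C}\mathbb P(\cG\in I)$ for every open interval $I$.
\end{lem}

To verify these conditions we need some notation. Call $n\in\OO$ \emph{primary} if $n\equiv1\pmod3$. Put $\lambda=1-\omega$, and let $\cM_k$ be the set of $\lambda^jn$ with $j\ge0$ and $n$ primary. It contains one generator of each non-zero ideal. For a function $U$ of a character, set
\[
\langle U\rangle=\sum_{\pi\in\mathcal P}U(\chi_\pi)(\log\N\pi)W(\N\pi/X)\Big/\sum_{\pi\in\mathcal P}(\log\N\pi)W(\N\pi/X).
\]
Let $\XX$ and $\YY$ be random completely multiplicative functions on $\cM_k$, equal to $1$ at $\lambda$, with independent values at the primary primes $\varpi$. The value $\XX(\varpi)$ is uniform on the cube roots of unity. The value $\YY(\varpi)$ is $0$ with probability $1/\N\varpi$, and is otherwise uniform on the cube roots of unity. We write $\EE_\XX U=\EE U(\XX)$ and $\EE_\YY U=\EE U(\YY)$.

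Let $\eta>0$ be a sufficiently small absolute constant. A \emph{short polynomial} is a sum
\[
\sB(\chi)=\sum_{\N\ell_1,\N\ell_2\le X^\eta}\frac{b(\ell_1,\ell_2)\chi(\ell_1)\ov\chi(\ell_2)}{\sqrt{\N(\ell_1\ell_2)}}
\]
over primary $\ell_1,\ell_2$, where $b(\ell_1,\ell_2)\ll\tau(\ell_1)\tau(\ell_2)$ uniformly in $X$. Put $\sL(\chi)=\prod_{\N\varpi\le X}(1-\chi(\varpi)\N\varpi^{-1/2})^{-1}$, including $\varpi=\lambda$.

\begin{prop}\label{first}
Formula \eqref{meanQ} holds. Moreover, for every short polynomial $\sB$,
\[
\langle\sB\rangle=\EE_\XX\sB+O(e^{-c_1\sqrt{\log X}}),\qquad \langle L(\half,\cdot)\sB\rangle=\EE_\XX[\sL\sB]+O(e^{-c_1\sqrt{\log X}}).
\]
\end{prop}

For the second moment we majorize the primes by Selberg's weights, as in \cite{BP}. Put $\eta_0=10^{-4}$. Fix real functions $f,F\in C_c^\infty(\mathbb R)$ such that $f(0)=1$, $f$ is supported in $[-\eta/2,\eta/2]$, $F=1$ on $[0,\frac12+\frac{\eta_0}2]$, and $F=0$ on $[\frac12+\eta_0,\infty)$. With $d$ primary, define
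\[
\nu(\chi)=\Big(\sum_d\mu(d)f\Big(\frac{\log\N d}{\log X}\Big)\prod_{\varpi\mid d}\big(1-\chi(\varpi)^3\big)\Big)^2,\qquad
\sA_t(\chi)=\sum_{m\in\cM_k}\frac{\chi(m)F(\log\N m/\log X)}{\N m^{1/2+(1+it)/\log X}}.
\]

\begin{prop}\label{second}
For each $J>0$ there is a constant $C_J$ such that, for every short polynomial $\sB$,
\[
\langle|L(\half,\cdot)\sB|^2\rangle\le C_J\log X\int_{\mathbb R}\EE_\YY\big[\nu|\sA_t\sB|^2\big]\frac{dt}{(1+|t|)^J}+o(1).
\]
\end{prop}

The count in Theorem \ref{thmQ} requires one more estimate. Its analogue over $k$ is due to de Faveri \cite{dF}.

\begin{prop}\label{third}
The sum of $|L(\frac12,\chi)|^2$ over the primitive cubic Dirichlet characters of conductor at most $Q$ is $O_\eps(Q^{1+\eps})$.
\end{prop}

Section 2 deduces Theorems \ref{thmQ} and \ref{thmk} from these propositions. Section 3 collects facts on cubic characters and contains the proof of Theorem \ref{thmLS}. The three propositions are proved in Sections 4, 5 and 6.

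\medskip
\noindent{\bf Notation.} The letter $\eps$ denotes an arbitrarily small positive number and $C$ a large constant; both may change from line to line. Implied constants may depend on $\eps$ and on the fixed test functions. We write $\N$ for the norm of $k$, $e(x)=e^{2\pi ix}$, and $\widetilde w$ for the Mellin transform of $w$. The functions $\mu$, $\Lambda$, $\tau$ are the M\"obius, von Mangoldt and divisor functions. In Sections 2--5 the variables $a,b,d,e,n,\ell$ are primary unless we say otherwise.

\section{DISTRIBUTIONS AND PROOFS OF THEOREMS \ref{thmQ} AND \ref{thmk}}

\begin{proof}[Proof of Theorem \ref{thmQ}]
Formula \eqref{meanQ} is part of Proposition \ref{first}. If $R$ primes in $[X,2X]$ have non-zero central value, then \eqref{meanQ}, Cauchy's inequality and Proposition \ref{third} give $X^2\ll RX^{1+\eps}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{criterion}]
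The pairs $(U_X,P_X)$ are tight. Pass to a sequence which attains the $\liminf$ and converges in law, say to $(U,P)$. By the method of moments $P$ is standard normal. The variables $U_Xq(P_X)$ are bounded in $L^2$, so
\[
\EE[Uq(P)]=\kappa\,\EE q(P),\qquad \EE|Uq(P)|^2\le C\,\EE|q(P)|^2 .
\]
Let $q$ tend to $1_I$ in Gaussian $L^2$ and almost everywhere, and put $g=\mathbb P(\cG\in I)$. We obtain $\EE[U1_I(P)]=\kappa g$ and, by Fatou's lemma, $\EE[|U|^21_I(P)]\le Cg$. If $p=\mathbb P(|U|>\kappa/2,\ P\in I)$, it follows that $\kappa g\le\kappa g/2+(Cgp)^{1/2}$. Thus $p\ge\kappa^2g/(4C)$. The event is open, so the portmanteau theorem completes the proof.
\end{proof}

Let $\mathcal S$ be the set of primary primes with $w_0<\N\varpi\le X^{1/(\log\log X)^2}$, where $w_0$ is a large absolute constant. Define
\[
\sD(\chi)=\sum_{\varpi\in\mathcal S}\frac{\chi(\varpi)}{\sqrt{\N\varpi}},\qquad \sP=\frac{\Re\sD}{\sqrt{\frac12\log\log X}},\qquad \sM(\chi)=\sum_\ell\frac{\mu(\ell)\chi(\ell)}{\sqrt{\N\ell}}f\Big(\frac{\log\N\ell}{\log X}\Big).
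\]
Let $K=\lfloor(\log\log X)^{3/2}\rfloor$, $e_K(x)=\sum_{j\le K}x^j/j!$ and $\kappa=(1-3^{-1/2})^{-1}$.

\begin{lem}\label{model}
Let $q$ be a fixed polynomial. As $X\to\infty$, uniformly in $t$ and with $C$ independent of $q$,
\begin{gather}
\EE_\XX q(\sP)\to\EE q(\cG),\qquad\EE_\XX[\sL\sM q(\sP)]\to\kappa\,\EE q(\cG),\label{m1}\\
(\log X)\,\EE_\YY\big[\nu|\sA_t\sM q(\sP)|^2\big]\le C(1+|t|)^C\big(\EE|q(\cG)|^2+o(1)\big),\label{m2}\\
(\log X)\,\EE_\YY\big[\nu|\sA_te_K(-\sD)|^2\big]\ll\big((1+|t|)\log\log X\big)^C,\qquad\EE_\XX|\sM e_K(\sD)|^2\ll(\log\log X)^C.\label{m3}
\end{gather}
\end{lem}

\begin{proof}
As in \cite[Appendix D]{GT}, write each of $f(x)$ and $F(x)$ as $\int g(v)e^{-(1+iv)x}dv$ with $g$ rapidly decreasing. Then $\sA_t$, $\sM$ and the sum inside $\nu$ become integrals of the respective finite products
\[
\prod_{\N\varpi\le X}\Big(1-\frac{\chi(\varpi)}{\N\varpi^{1/2+\alpha}}\Big)^{-1},\qquad
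\prod_{3<\N\varpi\le X}\Big(1-\frac{\chi(\varpi)}{\N\varpi^{1/2+\alpha}}\Big),\qquad
\prod_{3<\N\varpi\le X}\Big(1-\frac{1-\chi(\varpi)^3}{\N\varpi^{\alpha}}\Big),
\]
with shifts satisfying $\Re\alpha\ge0$. Let $Z=\prod Z_\varpi$ be the product which arises in this way from $1$ or $\sL\sM$ at $\chi=\XX$, or from $\nu|\sA_t\sM|^2$ at $\chi=\YY$. Put $\iota=0$ for $\XX$ and $\iota=1$ for $\YY$. Let $T=2+(\log X)\max|\alpha|$ and $\vartheta_\varpi=\min(1,T\log\N\varpi/\log X)$. Then
\[
\N\varpi^{-\alpha}=1+O(\vartheta_\varpi),\qquad\sum_{\N\varpi\le X}\vartheta_\varpi/\N\varpi\ll\log T.
\]
After integration over the shifts, a factor $T^C$ becomes $O((1+|t|)^C)$.

The factor $Z_\lambda$ is bounded. Let $\varpi\ne\lambda$. If $\chi(\varpi)=0$ then $Z_\varpi\ll\vartheta_\varpi$. Otherwise
\[
Z_\varpi=1+\big(z_1\chi(\varpi)+z_2\ov\chi(\varpi)\big)\N\varpi^{-1/2}+O(\vartheta_\varpi/\N\varpi)
\]
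with non-random $z_1,z_2\ll\vartheta_\varpi$. Hence $\EE Z_\varpi=1-\iota/\N\varpi+O(\vartheta_\varpi/\N\varpi)$, and $\EE Z\ll T^C(\log X)^{-\iota}$ by independence. For complex $|u|\le1$ we also have
\[
\EE\big[Z_\varpi\big(e^{u\Re\chi(\varpi)/\sqrt{\N\varpi}}-1\big)\big]=\frac{u^2}{4\N\varpi}+O\Big(|u|\Big(\frac{\vartheta_\varpi}{\N\varpi}+\frac1{\N\varpi^{3/2}}\Big)\Big).
\]
Since $w_0$ is large, we may divide by $\EE Z_\varpi$ for $\varpi\in\mathcal S$. This gives
\[
\EE[Ze^{u\Re\sD}]=\EE Z\cdot\exp\Big(\frac{u^2}4\sum_{\varpi\in\mathcal S}\frac1{\N\varpi}+O(|u|\log T)\Big).
\]
The sum over $\mathcal S$ is asymptotic to $\log\log X$. Take $u=y/\sqrt{\frac12\log\log X}$ and apply Cauchy's formula on $|y|=1$. We get
\[
\EE[Zq(\sP)]=\EE Z\cdot\EE q(\cG)+o\big(T^C(\log X)^{-\iota}\big).
\]
Using this with $|q|^2$ in place of $q$ and integrating proves \eqref{m2}. The case $Z=1$ gives the first part of \eqref{m1}. For $\sL\sM$ we have
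\[
\EE Z=\kappa\prod_{3<\N\varpi\le X}\frac{1-\N\varpi^{-3/2-\alpha}}{1-\N\varpi^{-3/2}}=\kappa+O(|\alpha|),
\]
and $f(0)=1$ gives the second part.

For \eqref{m3}, let $Z$ be the product arising from $\nu|\sA_te^{-u\sD}|^2$ at $\YY$, or from $|\sM e^{u\sD}|^2$ at $\XX$. If $|u|\le2$, then $\EE Z_\varpi=1+O(1/\N\varpi)$, so $\EE Z\ll(\log X)^C$. If $u=1$ and $\varpi\in\mathcal S$, the linear terms cancel up to $O(\vartheta_\varpi\N\varpi^{-1/2})$. As $\chi(\varpi)$ and $\chi(\varpi)^2$ have mean zero, we then have
\[
\EE Z_\varpi=1-\iota/\N\varpi+O(\vartheta_\varpi/\N\varpi+\N\varpi^{-3/2}).
\]
The remaining primes have $\sum1/\N\varpi\ll\log\log\log X$. Therefore $\EE Z\ll(T\log\log X)^C(\log X)^{-\iota}$ when $u=1$. This proves \eqref{m3} with $\exp$ in place of $e_K$. Finally,
\[
e^x-e_K(x)=\frac1{2\pi i}\oint_{|u|=2}\frac{e^{ux}\,du}{u^{K+1}(u-1)}.
\]
Minkowski's inequality completes the proof, since $2^{K}$ exceeds every fixed power of $\log X$.
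\end{proof}

\begin{proof}[Proof of Theorem \ref{thmk}]
Regard $\langle\cdot\rangle$ as an expectation, and write $L=L(\frac12,\chi_\pi)$. For large $X$, all of
\[
q(\sP),\quad \sM q(\sP),\quad |\sD|^2,\quad e_K(-\sD),\quad |\sM e_K(\sD)|^2
\]
are short polynomials. By Propositions \ref{first} and \ref{second}, with \eqref{m1} and \eqref{m2}, Lemma \ref{criterion} applies to $U_X=L\sM$ and $P_X=\sP$.

Next, $\langle|\sD|^2\rangle\ll\log\log X$. So with probability $1-o(1)$ we have $|\sD|\le\log\log X$, and then $e_K(\pm\sD)\sim e^{\pm\sD}$. The two propositions, \eqref{m3} and Markov's inequality now show that, with probability $1-o(1)$,
\[
|Le^{-\sD}|+|\sM e^{\sD}|\le(\log\log X)^C .
\]
Since $L_\pi(\frac12)=|L|^2$, on this event we have
\[
\frac{\log L_\pi(\frac12)}{\sqrt{2\log\log\N\pi}}\le\sP+o(1),
\]
with equality up to $o(1)$ if $|L\sM|>\kappa/2$. As $\sP$ is asymptotically normal, both assertions follow for the measure $\langle\cdot\rangle$.

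For the unweighted lower bound, fix one $W$ and count only the primes with norm in $[X/2,X]$. For the upper bound, let $W$ increase to the indicator function of $(1,2)$ and sum over dyadic ranges.
\end{proof}

\section{PRELIMINARIES ON CHARACTERS}

\subsection{Cubic residue symbols and Gauss sums}
The following facts are standard; see \cite{BY,HBP}. For primary $a,b$ and $r\in\OO$ we have
\[
\chi_a(b)=\chi_b(a),\qquad \ov{\chi_a(r)}=\chi_{\bar a}(\bar r),\qquad\chi_a(-1)=1.
\]
For $r\ne0$, the map $\psi_r:n\mapsto\chi_n(r)$ is a Hecke character modulo $9r$. The primitive character inducing it determines, and is determined by, the class of $r$ in $k^\times/k^{\times3}$. Its conductor is a divisor of $9$ times the product of the primes $\varpi\nmid3$ whose exponent in $r$ is not divisible by $3$. With $\mathcal U=\{\omega^i\lambda^j:0\le i,j\le2\}$, the supplementary laws give
\begin{equation}\label{mod9}
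1_{n\equiv1\ (9)}=\frac19\sum_{u\in\mathcal U}\chi_n(u).
\end{equation}

Put $g(r,n)=\sum_{x\bmod n}\chi_n(x)e(\mathrm{Tr}(rx/n))$ and $\gamma(n)=g(1,n)/\sqrt{\N n}$. Then $|\gamma(n)|=\mu^2(n)$, and $g(r,n)=\ov\chi_n(r)g(1,n)$ if $n$ is square free or prime to $r$. For all primary $a,b$,
\begin{equation}\label{twist}
\gamma(ab)=\gamma(a)\gamma(b)\ov\chi_b(a).
\end{equation}
If $\N n$ is square free, then $g(1,n)$ is also the Gauss sum of the even primitive Dirichlet character $\chi_n|_\ZZ$. If $n$ is a square free rational integer, then $\gamma(n)=1$ and $\chi_n(\sqrt{-3})=1$.

Suppose that $\xi$ is a function on $\OO/q\OO$ and that $w(|z|^2)$ is a Schwartz function on $\mathbb C$. Poisson summation reads
\begin{equation}\label{poisson}
\sum_{c\in\OO}\xi(c)w\Big(\frac{\N c}X\Big)=\frac X{\N q}\sum_{h\in\OO}\widehat\xi(h)\,\check w\Big(\frac{X\N h}{\N q}\Big),\qquad\widehat\xi(h)=\sum_{x\bmod q}\xi(x)e\Big(\mathrm{Tr}\frac{hx}{\sqrt{-3}\,q}\Big).
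\end{equation}
Here $\check w$ depends only on $w$, and $y^j\check w^{(j)}(y)\ll(1+y)^{-A}$ for all $j,A\geq0$.

\subsection{Large sieve inequalities}
We start from \cite[Theorem 2]{HB00}.

\begin{lem}[\bf Heath-Brown]\label{HB}
With $a,b$ square free,
\[
\sum_{\N a\le A}\Big|\sum_{\N b\le B}\beta_b\chi_a(b)\Big|^2\ll(AB)^\eps\big(A+B+(AB)^{2/3}\big)\sum_b|\beta_b|^2 .
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thmLS}]
Let $\Delta_0(Q,M)$ be the least constant for which the left side is at most $\Delta_0(Q,M)\|\beta\|^2$. Following \cite{BY}, we first show that
\begin{equation}\label{step1}
\Delta_0(Q,M)\ll M+Q^{5/3+\eps}.
\end{equation}
We give the argument because it is essential here that $m$ is not restricted to be square free.

Insert the weight $w(m/M)$, where $w(x)=e^{-\pi x^2}$, sum over $m\in\ZZ$, and open the square. The terms $n_1=n_2$ contribute $O(M\|\beta\|^2)$. In the other terms write $n_1=dea$ and $n_2=d\bar e\bar b$, with $\N(deab)$ square free, and put $c=\bar eab\ne1$. Then $\chi_{n_1}(m)\ov\chi_{n_2}(m)=1_{(m,\N d)=1}\chi_c(m)$. By M\"obius inversion, Poisson summation over $\ZZ$ and Mellin inversion, the sum over $m$ equals
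\[
\gamma(c)\sum_{j\mid\N d}\mu(j)\chi_c(j)\sum_{0\ne h\in\ZZ}\ov\chi_c(h)\frac1{2\pi i}\int_{(1+\eps)}\widetilde w(s)\Big(\frac jM\Big)^{s-1}\frac{\N c^{\,s-1/2}}{|h|^s}\,ds .
\]
The sum over $h$ and the integral converge absolutely, and $\N c\le Q^2$. For fixed $d,e,j,h,s$, identity \eqref{twist} leaves us with $O(Q^{1+\eps})$ times a bilinear form
\[
\sum_{(a,\bar b)=1}\alpha_a\alpha'_b\ov\chi_b(a),\qquad|\alpha_a|\le|\beta_{dea}|,\quad|\alpha'_b|\le|\beta_{d\bar e\bar b}|.
\]
Here the condition $(a,b)=1$ is enforced by the symbol, and the terms with $c=1$ have been restored at a total cost $O(Q^\eps\|\beta\|^2)$. Remove the condition $(a,\bar b)=1$ by M\"obius inversion. Lemma \ref{HB} then bounds the form by $Q^{2/3+\eps}\|\alpha\|\|\alpha'\|$. Summing over $d,e$ by Cauchy's inequality and the divisor bound gives \eqref{step1}.

We now lengthen the sum by cubes, which do not change the characters. Lengthening by primes appears in \cite{HB95}, and perfect powers play a similar role in \cite{OAI}. By duality, $\Delta_0(Q,M)$ is also the best constant for the transposed inequality. Let $\mathcal L$ be the set of rational primes in $(L,2L]$, where $L\ge L_0Q^\eps$ and $L_0=L_0(\eps)$ is large. For $\N n\le Q$, at least half of these primes do not divide $\N n$, so $\sum_{p\in\mathcal L}\chi_n(p^3)\ge|\mathcal L|/2$. Hence
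\begin{align*}
\frac{|\mathcal L|^2}4\sideset{}{'}\sum_{\N n\le Q}\Big|\sum_{m\le M}z_m\chi_n(m)\Big|^2&\le\sideset{}{'}\sum_{\N n\le Q}\Big|\sum_{m\le M}\sum_{p\in\mathcal L}z_m\chi_n(mp^3)\Big|^2\\
&\ll\Delta_0(Q,8ML^3)(ML)^\eps|\mathcal L|\,\|z\|^2 .
\end{align*}
By \eqref{step1}, $\Delta_0(Q,M)\ll(QML)^\eps(ML^2+Q^{5/3}/L)$. The theorem follows on taking $L=L_0Q^\eps(1+Q^{5/9}M^{-1/3})$.
\end{proof}

From now on we treat the two families together. In (Case 1) let $\cM$ be the set of positive integers, with $\|m\|=m$. In (Case 2) let $\cM=\cM_k$, with $\|m\|=\N m$. In both cases $\N m\le\|m\|^2$, and there are $O(Y)$ elements $m\in\cM$ with $\|m\|\le Y$. Put
\[
\Delta(Q,Y)=Y+(QY)^{2/3}+Q^{10/9}Y^{1/3}.
\]

\begin{lem}\label{LS}
Let $Q,Y\ge1$, $|\beta_n|\le1$ and $0\ne r\in\OO$. In both cases,
\begin{gather}
\sum_{\|m\|\le Y}\Big|\sum_{\N n\le Q}\beta_n\chi_n(m)\Big|^2\ll(QY)^\eps Q\,\Delta(Q,Y),\label{ls1}\\
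\sum_{\substack{\|m\|\le Y\\ mr\text{ not a cube}}}|L(\half+it,\psi_{mr})|^2\ll Y^{13/9+\eps}\big(\N r(1+|t|)\big)^2 .\label{ls2}
\end{gather}
\end{lem}

\begin{proof}
Write $n=en'$, with $\N e$ square full and $\N n'$ square free and prime to $\N e$. As $\sum_{\N e\le Q}\N e^{-1/2}\ll Q^\eps$, Minkowski's inequality reduces \eqref{ls1} to the case of square free $\N n$. Then (Case 1) follows from Theorem \ref{thmLS}.

In (Case 2) write $m=\lambda^jm_1m_2^2m_3^3$ with $m_1m_2$ square free. Restrict to $\N m_i\asymp M_i$, where $M_1M_2^2M_3^3\ll Y$. Apply Lemma \ref{HB} to the longer of the variables $m_1,m_2$, of size $M'$ say, with the other variables fixed. For each $j$ these take $R\ll\min(M_1,M_2)M_3$ values. We have $RM'\ll Y$, $R\ll Y^{1/3}$ and $RM'^{2/3}\ll Y^{2/3}$, which proves \eqref{ls1}.

The conductor of $\psi_{mr}$ has norm $O(Y^2\N r)$. Use the approximate functional equation \cite[Theorem 5.3]{IK} for the primitive character, apply partial summation, and factor out the primes dividing $3mr$. With $Z=(Y\N r^{1/2}(1+|t|))^{1+\eps}$ this gives
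\[
L(\half+it,\psi_{mr})\ll Z^\eps\max_{Z'\le Z}\Big|\sum_{\N n\le Z'}\chi_n(mr)\N n^{-1/2-it}\Big| .
\]
Completing the sum with additive characters of $\N n$ removes the maximum at a logarithmic cost. Applying \eqref{ls1} on dyadic ranges bounds the left side of \eqref{ls2} by $Z^\eps\Delta(Z,Y)$, which suffices.
\end{proof}

\subsection{Kubota's series}
Let $Z(h,s)=\sum_ng(h,n)\N n^{-1/2-s}$. The continuation and residue below are due to Patterson \cite{Pat}, and the mean square is the Lindel\"of-on-average estimate of \cite{DDDS}. All the statements can be found in \cite[Section 6]{DDDS}, where $Z(h,s)$ is written $\psi(h,s+\frac12)$.

\begin{lem}[\bf Patterson; David--de Faveri--Dunn--Stucky]\label{Kub}
Let $h\in\OO$ be cube free. Then $Z(h,s)$ is holomorphic in $\Re s>\frac12$, apart from at most a simple pole at $s=\frac56$ with residue $O(\N h^{-1/6})$. It has polynomial growth in vertical strips there. For small $\eps>0$, summing over cube free $h$,
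\[
\sum_{\N h\le H}|Z(h,\half+\eps+it)|^2\ll H^{1+\eps}(1+|t|)^C .
\]
\end{lem}

We need a version with a coprimality condition. For $r\neq0$ put $\Psi(r,s)=\sum_n\gamma(n)\ov\chi_n(r)\N n^{-s}$. Write $r=ur_1r_2^2v^3$, with $u\in\mathcal U$, $v\in\OO$, and $r_1,r_2$ primary with square free product.

\begin{lem}\label{Psi}
Lemma \ref{Kub} holds for $\Psi(r,s)$ and all $r\ne0$, with residue $O(\N r^\eps\N r_1^{-1/6})$ and with $H^{1+O(\eps)}$ in the mean square. In particular, for smooth $w$ supported in $[\frac12,2]$ and $A>0$,
\begin{equation}\label{typeI}
\sum_n\gamma(n)\ov\chi_n(r)w(\N n/A)\ll A^{5/6}\,\N r\,\max_{j\le C}\|w^{(j)}\|_\infty .
\end{equation}
\end{lem}

\begin{proof}
We remove the coprimality condition as in \cite{HBP}. Let $Z_q(h)$ be the series $Z(h,s)$ restricted to $(n,q)=1$. Let $r_3$ be the product of the primary primes dividing $v$ but not $r_1r_2$. Then $\Psi(r,s)=Z_{r_1r_2r_3}(ur_1r_2^2)$.

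Take a primary prime $\varpi\nmid hq$, and put $x=\N\varpi^{-s}$ and $\theta=\gamma(\varpi)\ov\chi_\varpi(h)$. For any $h'$ and coprime $n_1,n_2$ we have $g(h',n_1n_2)=g(h',n_1)g(h'n_1,n_2)$. Evaluating the Gauss sums modulo powers of $\varpi$ gives
\begin{gather*}
Z_q(h)=Z_{q\varpi}(h)+\theta xZ_{q\varpi}(h\varpi),\qquad Z_q(h\varpi)=Z_{q\varpi}(h\varpi)+\bar\theta\,\N\varpi^{1/2}x^2Z_{q\varpi}(h),\\
Z_q(h\varpi^2)=(1-\N\varpi^{1/2}x^3)Z_{q\varpi}(h\varpi^2).
\end{gather*}
The first two equations have determinant $1-\N\varpi^{1/2}x^3$. Solving at one prime after another, we obtain
\[
\Psi(r,s)=\sum_{d\mid r_1}\sum_{e\mid r_3}c_{d,e}(s)Z(uer_1r_2^2/d,s),
\]
where $c_{d,e}$ is holomorphic and $O(\N r^\eps\N(de)^{-\Re s})$ in $\Re s>\frac12$. This gives the continuation and the residue.

If $h=uer_1r_2^2/d$, then $r$ is $hde^2$ times a cube. So given $h,d,e$ there are $O((H/\N h)^{1/3})$ possible $r$ with $\N r\le H$. On $\Re s=\frac12+\eps$, Cauchy's inequality therefore gives
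\[
\sum_{\N r\le H}|\Psi(r,s)|^2\ll H^{\eps}\sum_{\N h\le H}(H/\N h)^{1/3}|Z(h,s)|^2,
\]
and Lemma \ref{Kub} applies. Mellin inversion now gives \eqref{typeI}.
\end{proof}

\subsection{The approximate functional equation}
In (Case 1) let $\pi$ be a primary prime of prime norm, and let $L(s,\chi_\pi)$ be the Dirichlet $L$-function of $\chi_\pi|_\ZZ$. Each cubic Dirichlet character of prime conductor arises exactly once in this way. In (Case 2) let $\pi\in\mathcal P$ and take the Hecke $L$-function. In both cases the root number is $\gamma(\pi)$; see \cite{BY,DDDS}. By \cite[Theorem 5.3]{IK}, for any $Y>0$,
\begin{equation}\label{afe}
L(\half,\chi_\pi)=\sum_{m\in\cM}\frac{\chi_\pi(m)}{\|m\|^{1/2}}V\Big(\frac{\|m\|}Y\Big)+\gamma(\pi)\sum_{m\in\cM}\frac{\ov\chi_\pi(m)}{\|m\|^{1/2}}V\Big(\frac{\|m\|Y}{\N\pi}\Big).
\end{equation}
Here $V(x)=\frac1{2\pi i}\int_{(1)}G(s)x^{-s}\frac{ds}s$, where
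\[
G(s)=\begin{cases}\pi^{-s/2}\Gamma(\frac14+\frac s2)/\Gamma(\frac14)&\text{in (Case 1),}\\(\sqrt3/2\pi)^s\Gamma(\frac12+s)/\Gamma(\frac12)&\text{in (Case 2).}\end{cases}
\]
The function $V$ is real, $V(x)=1+O(x^{1/10})$, and $x^jV^{(j)}(x)\ll(1+x)^{-A}$ for all $j,A\geq0$.

\section{PROOF OF PROPOSITION \ref{first}}

Let $\delta(r)$ be $1$ if $r$ is a cube and $0$ otherwise. The two sums in \eqref{afe} lead to
\[
R(r)=\sum_n\Lambda(n)\chi_n(r)W\Big(\frac{\N n}X\Big)-\delta(r)\widehat WX,\qquad G(r;w)=\sum_n\Lambda(n)\gamma(n)\ov\chi_n(r)w\Big(\frac{\N n}X\Big).
\]

\subsection{Application of a zero density estimate}

\begin{lem}\label{small}
There are small constants $\theta,c_2>0$ such that
\[
\sum_\psi\N\mathfrak f_\psi^{-1/4}\Big|\sum_{\mathfrak a}\Lambda(\mathfrak a)\psi(\mathfrak a)W\Big(\frac{\N\mathfrak a}X\Big)-1_{\psi=1}\widehat WX\Big|\ll Xe^{-c_2\sqrt{\log X}},
\]
where $\psi$ runs over the primitive Hecke characters of $k$ with $\psi^3=1$ and conductor satisfying $\N\mathfrak f_\psi\le X^{3\theta}$.
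\end{lem}

\begin{proof}
The term $\psi=1$ is covered by the prime ideal theorem. The other characters are not real. So, for $Q,T\ge2$ and $\N\mathfrak f_\psi\le Q$, their zeros $\rho$ with $|\Im\rho|\le T$ satisfy $\Re\rho\le1-c_3/\log QT$ \cite[Theorem 5.35]{IK}. By the density theorem of \cite{Hux}, the total number of these zeros with $\Re\rho\ge\sigma$ is $O((QT)^{C(1-\sigma)}(\log QT)^C)$.

Choose $\theta<1/(10C)$. The inner sum is $-\sum_\rho\widetilde W(\rho)X^\rho+O(\log X)$, and the zeros with $|\Im\rho|>X^\theta$ are negligible. A dyadic block with $\N\mathfrak f_\psi\asymp Q$ and $2+|\Im\rho|\asymp T\ll X^\theta$ has $(QT)^C\le X^{1/2}$. It therefore contributes
\[
\ll X(\log X)^{C+1}(QT)^{-1/4}\exp\Big(-\frac{c_3\log X}{2\log QT}\Big).
\]
One of the last two factors is at most $e^{-2c_2\sqrt{\log X}}$ for a suitable $c_2$, and the lemma follows.
\end{proof}

\subsection{Evaluation of the principal sum}

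\begin{lem}\label{large}
There is $\delta_0>0$ such that, for $X^\theta\le Y\le X^{0.68}$ and $0<\N r\le X$,
\[
\sum_{\|m\|\le Y}|R(mr)|\ll X^{1-\delta_0}Y^{1/2}\N r^2 .
\]
\end{lem}

\begin{proof}
The $O(Y^{1/3})$ values of $m$ for which $mr$ is a cube contribute $O(XY^{1/3})$. We omit them from now on.

Choose a fixed integer $J$ with $J\theta>2$. Heath-Brown's identity \cite[Proposition 13.3]{IK} holds equally for primary elements. For $\N n\le2X$, it writes $\Lambda(n)$ as a combination of convolutions of at most $2J$ functions. Each of these is $1$, $\log\N$, or $\mu$ restricted to norms at most $Y^{1/2}$. Insert smooth dyadic partitions of unity and separate the variables in $W$ by Mellin inversion. It then suffices to bound
\[
\Sigma=\sum_{\|m\|\le Y}\prod_i|S_i(m)|,\qquad S_i(m)=\sum_na_i(n)\chi_n(mr)\N n^{-it}w(\N n/Q_i),\qquad\prod_iQ_i\asymp X,
\]
where each $a_i$ is one of the three functions. Below, $\lesssim$ hides a factor $X^\eps(\N r(1+|t|))^2$.

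Let $S$ be a product of some of the $S_i$, and call the product $Q$ of the corresponding $Q_i$ its length. By \eqref{ls1},
\begin{equation}\label{g1}
\sum_m|S(m)|^2\lesssim Q\Delta(Q,Y).
\end{equation}
Suppose that $S$ is a single factor of length $Q>Y$. Then its coefficient is $1$ or $\log\N$, and the $L$-function of $\psi_{mr}$ is entire. Mellin inversion on the critical line and \eqref{ls2} give
\begin{equation}\label{g2}
\sum_m|S(m)|^2\lesssim QY^{13/9}.
\end{equation}

Put $\varrho=1/200$. Call $S$ \emph{good} if $Y^{1/2+\varrho}<Q\le Y^{1+2\varrho}$, or if it is a single factor with $Q>Y^{1+2\varrho}$. By \eqref{g1} and \eqref{g2}, a good product satisfies
\begin{equation}\label{good}
\sum_m|S(m)|^2\lesssim\min\big(Q^2Y^{1/2-\varrho/3},\ QY^{13/9+3\varrho}\big).
\end{equation}
Every collection of factors of total length greater than $Y^{1/2+\varrho}$ contains a good product. Indeed, if one factor is longer than $Y^{1/2+\varrho}$, take it alone. Otherwise multiply factors until the length first exceeds $Y^{1/2+\varrho}$.

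Choose a good product $S$. If the remaining factors contain another good product, apply Cauchy's inequality to these two and bound the other factors trivially. The first estimate in \eqref{good} gives $\Sigma\lesssim XY^{1/2-\varrho/3}$.

If they do not, their product has length $Q'\le Y^{1/2+\varrho}$, so $\Delta(Q',Y)\ll Y^{1+\varrho}$. Now \eqref{g1} and the second estimate in \eqref{good} give
\[
\Sigma\lesssim\big(QY^{13/9+3\varrho}\cdot Q'Y^{1+\varrho}\big)^{1/2}\ll X^{1/2}Y^{1/2}Y^{13/18+2\varrho}\le X^{0.998}Y^{1/2}.
\]
Since $Y\ge X^\theta$, both bounds save a fixed power of $X$.
\end{proof}

\subsection{Evaluation of the dual sum}

\begin{lem}\label{dual}
Let $w_m$ be smooth functions supported in $[1,2]$, with derivatives bounded uniformly in $m$. For $1\le M\le X^{0.33}$ and $0<\N r\le X$,
\[
\sum_{\|m\|\le M}|G(mr;w_m)|\ll X^{0.999}M^{1/2}\N r .
\]
\end{lem}

\begin{proof}
As in \cite{HBP,HB00}, apply Vaughan's identity \cite[Proposition 13.4]{IK}, with both parameters equal to $X^{1/3}$. By \eqref{twist} it gives $O(1)$ sums
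\[
\sum_{a,b}\alpha_a\gamma(a)\ov\chi_a(mr)\,\beta_b\gamma(b)\ov\chi_b(amr)\,w_m(\N(ab)/X),\qquad\alpha_a,\beta_b\ll X^\eps .
\]
In a sum of type I we have $\N a\le X^{1/3}$, and $\beta_b$ is $1$ or $\log\N b$. In a sum of type II we have $\N a,\N b\ll X^{2/3}$. Only square free $a$ and $b$ contribute.

After dyadic subdivision and Mellin inversion, Lemma \ref{HB} bounds a sum of type II by $X^{5/6+\eps}$. Summing over $m$ gives $MX^{5/6+\eps}\ll X^{0.999}M^{1/2}$.

In a sum of type I, Lemma \ref{Psi} bounds the sum over $b$ by
\[
X^\eps\Big(\frac X{\N a}\Big)^{5/6}\N\Big(\frac a{(a,mr)}\Big)^{-1/6}+X^\eps\Big(\frac X{\N a}\Big)^{1/2}\int_{\mathbb R}\frac{|\Psi(amr,\frac12+\eps+it)|}{(1+|t|)^{J}}\,dt
\]
for any $J$. The first term sums over $a$ and $m$ to $O(MX^{5/6+\eps})$.

For the second term restrict to $\N a\asymp A$. There are $O(AM)$ pairs $(a,m)$. Each value of $amr$ occurs $O(X^\eps)$ times and has norm $O(AM^2\N r)$. By Cauchy's inequality and Lemma \ref{Psi}, the total is
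\[
\ll X^\eps(X/A)^{1/2}(AM)^{1/2}(AM^2\N r)^{1/2}\ll X^{2/3+\eps}M^{3/2}\N r^{1/2}.
\]
This is acceptable because $\frac23+0.33<0.999$.
\end{proof}

\subsection{Completion of the proof}
Take $Y=X^{0.675}$ in \eqref{afe}, multiply by $(\log\N\pi)W(\N\pi/X)$, and sum over $\pi$. In (Case 1) put $r=1$. In (Case 2) multiply also by $\sB(\chi_\pi)$ and detect $\pi\in\mathcal P$ by \eqref{mod9}. This introduces twists $\chi_\pi(r)$ with $r=u\ell_1\ell_2^2$ and $\N r\le9X^{3\eta}$. The absolute values of their coefficients sum to $O(X^{\eta+\eps})$.

The sums over $m$ may be truncated at $X^{0.68}$ and $X^{0.33}$ respectively. Extending the sum over $\pi$ to all primary prime powers then costs $O(X^{0.85+\eta})$.

The dual sum is a combination of the sums $G(mr^2;w_m)$, where $w_m(x)=W(x)V(\|m\|Y/(xX))$. By Lemma \ref{dual} it saves a power of $X$ if $\eta$ is small.

In the principal sum, the sum over primes is $\delta(mr)\widehat WX+R(mr)$. By Lemma \ref{large}, the terms $R(mr)$ with $\|m\|>X^\theta$ also save a power of $X$ if $\eta$ is small.

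Group the terms with $\|m\|\le X^\theta$ by the primitive character $\psi$ inducing $\psi_{mr}$. We have $\N\mathfrak f_\psi\le X^{3\theta}$, and passing to $\psi$ changes each sum over primes by $O(\log^2X)$. We claim that the total weight attached to $\psi$ is
\begin{equation}\label{weight}
\ll(\log X)^C\,\N\mathfrak f_\psi^{-1/4}.
\end{equation}
In (Case 1), $\psi$ determines the cube free part $m_0$ of $m$, and the weight is $O(m_0^{-1/2})$ with $\N\mathfrak f_\psi\le81m_0^2$. In (Case 2), bound $\sum\tau(\ell_1)\tau(\ell_2)\N(m\ell_1\ell_2)^{-1/2}$ by an Euler product. Its factor at a primary prime $\varpi$ is $O(\N\varpi^{-1/2})$ if $\varpi\mid\mathfrak f_\psi$, and $1+O(1/\N\varpi)$ otherwise. This proves \eqref{weight}. By Lemma \ref{small}, these terms contribute $O(Xe^{-c_2\sqrt{\log X}/2})$.

It remains to evaluate the terms $\delta(mr)\widehat WX$. In (Case 1) they give
\[
\widehat WX\sum_{j\ge1}j^{-3/2}V(j^3/Y)=\widehat WX\big(\zeta(\tfrac32)+O(Y^{-1/10})\big),
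\]
which proves \eqref{meanQ}. In (Case 2) we have $\sum_{u\in\mathcal U}\delta(um\ell_1\ell_2^2)=\EE\,\XX(m\ell_1\ell_2^2)$. So they give
\[
\frac{\widehat WX}9\,\EE\Big[\sB(\XX)\sum_{m\in\cM_k}\frac{\XX(m)}{\sqrt{\N m}}V\Big(\frac{\N m}Y\Big)\Big].
\]
For fixed $\ell_1,\ell_2$, the contributing $m$ have the form $\lambda^jm_0n^3$ with $m_0$ fixed. Over these $m$ we have $\sum\N m^{-1/2}(\N m/Y)^{1/10}\ll Y^{-1/10}$. Hence the inner sum may be replaced by $\sL(\XX)$, with total error $O(X^{1+\eta+\eps}Y^{-1/10})$.

The sum of $\sB(\chi_\pi)$ alone is evaluated in the same way, with only $m=1$ present. The case $\sB=1$ gives the denominator of $\langle\cdot\rangle$. The expectations are $O((\log X)^C)$ by \eqref{weight}, so division completes the proof. \qed

\section{PROOF OF PROPOSITION \ref{second}}

The polynomial $\sA_t$ is slightly longer than $X^{1/2}$, where Lemma \ref{HB} ceases to be sharp enough. As in \cite{DDDS}, we use cancellation among Gauss sums to pass this point.

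\begin{lem}\label{twisted}
For primary $\ell$ with $\N\ell\le X$,
\[
\sum_{c\equiv1\ (9)}W\Big(\frac{\N c}X\Big)\chi_c(\ell)|\sA_t(\chi_c)|^2=\frac{\check W(0)}{81}X\,\EE\big[\YY(\ell)|\sA_t(\YY)|^2\big]+O\big(X^{1-1/2000}(\N\ell(1+|t|))^C\big).
\]
\end{lem}

\begin{proof}
Open the square and fix the powers of $\lambda$ in the two variables, noting that $\chi_c(\lambda)=1$. Their primary parts $m_1,m_2$ then have weight $\N(m_1m_2)^{-1/2}\phi_1(\N m_1)\phi_2(\N m_2)$. Here $\phi_i(x)=0$ for $x>X^{1/2+\eta_0}$, and $x^j\phi_i^{(j)}(x)\ll(1+|t|)^j$.

Put $r=\ell m_1m_2^2$, and let $r^*$ be its radical. By reciprocity $\xi(c)=1_{c\equiv1\,(9)}\chi_c(r)$ is periodic modulo $9r^*$, with mean $\EE\,\YY(r)/81$. So the frequency $h=0$ in \eqref{poisson} gives the main term. Let $T(r)$ be the contribution of $h\ne0$. Evaluating the local Gauss and Ramanujan sums gives $|\widehat\xi(h)|\le(\N r^*)^{1/2}\N((h,r^*))^{1/2}$, whence $T(r)\ll(\N r^*)^{1/2+\eps}$. Each pair $(m_1,m_2)$ thus contributes $O(X^\eps\N\ell^{1/2})$ to the error.

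Write $m_1=ea$ and $m_2=e'b$, where $ab$ is the product of the primes which divide $m_1m_2$ exactly once and do not divide $\ell$. A prime dividing $ee'$ either divides $\ell$ or divides $ee'$ at least twice. Hence $\sum_{e,e'}\N(ee')^{-2/3}\ll\N\ell^\eps$. It follows that the pairs with $\N(ee')>X^{1/400}$ number $O(X^{1+2\eta_0-1/1200+\eps})$, and their contribution is acceptable.

Now fix $e,e'$ with $\N(ee')\le X^{1/400}$, and put $r'=\ell ee'^2$ and $q=9r'$. For fixed $b$, the variable $a$ runs over all square free elements prime to $br'$. By \eqref{mod9},
\[
\xi=\frac19\sum_{u\in\mathcal U}\xi_u\,\chi_a\ov\chi_b,\qquad\xi_u(c)=1_{c\equiv1\,(3)}\chi_c(ur').
\]
The function $\xi_u$ has period $q$, and $\xi_u(ax)=\chi_a(ur')\xi_u(x)$. Use \eqref{poisson} with modulus $qab$. By the Chinese remainder theorem and $\chi_a(b)\ov\chi_b(a)=1$,
\[
\widehat\xi(h)=\sqrt{\N(ab)}\sum_{u\in\mathcal U}z_u(h,b)\,\gamma(a)\ov\chi_a(hr_u),\qquad r_u=(\sqrt{-3}\,uqr')^2,
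\]
where $z_u(h,b)$ is independent of $a$ and $|z_u(h,b)|\le\N q$. The right side vanishes unless $a$ is square free and prime to $r'$. The contribution of $e,e'$ is therefore
\begin{equation}\label{ee}
\ll X\sum_u\sum_{\N b\le X^{1/2+\eta_0}}\frac1{\N b}\sum_{h\ne0}\Big|\sum_{(a,b)=1}\frac{\gamma(a)\ov\chi_a(hr_u)}{\N a}\phi_1(\N(ea))\,\check W\Big(\frac{X\N h}{\N(qab)}\Big)\Big| .
\end{equation}

Restrict smoothly to $\N a\asymp A\ll X^{1/2+\eta_0}$, and put $y=X/(A\N(qb))$. Remove the condition $(a,b)=1$ by summing over $d\mid(a,b)$. By \eqref{twist}, the sum over $a/d$ has the form \eqref{typeI} with twist $dhr_u$. We use the better of \eqref{typeI} and the trivial bound, noting that $\min(A^{5/6}\N d,A/\N d)\le A^{11/12}$. The inner sum in \eqref{ee} is then
\[
\ll X^\eps A^{-1/12}\,\N h\,\N q^4(1+|t|)^C(1+y\N h)^{-3}.
\]
We have $\sum_{h\ne0}\N h(1+y\N h)^{-3}\ll y^{-2}$. So \eqref{ee} is $O(X^{23/24+4\eta_0+\eps}\N q^6(1+|t|)^C)$. Summing over $e,e'$ replaces $\N q^6$ by $\N\ell^6X^{13/400+\eps}$, and the lemma follows.
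\end{proof}

\begin{proof}[Proof of Proposition \ref{second}]
We may assume that $J$ is large. Let $\varphi$ be a smooth even probability density supported in $[-\eta_0/3,\eta_0/3]$. Take $Y=\N\pi^{1/2}X^v$ in \eqref{afe} and integrate against $\varphi(v)\,dv$. The two sums become complex conjugates, so
\[
|L(\half,\chi_\pi)|\le2\Big|\sum_{m\in\cM_k}\frac{\chi_\pi(m)}{\sqrt{\N m}}V_1\Big(\frac{\N m}{\sqrt{\N\pi}}\Big)\Big|,\qquad V_1(x)=\frac1{2\pi i}\int_{(1/\log X)}G(s)\Big(\int\varphi(v)X^{vs}dv\Big)\frac{ds}{sx^s}.
\]
For $\N\pi\in[X,2X]$, the decay of $V$ lets us insert $F(\log\N m/\log X)$ with error $O(X^{-10})$. Put $s=(1+it)/\log X$. Then $G(s)\N\pi^{s/2}$ is bounded, and the integral over $v$ decays rapidly in $t$. By Cauchy's inequality,
\[
|L(\half,\chi_\pi)|^2\ll_J\int_{\mathbb R}|\sA_t(\chi_\pi)|^2(1+|t|)^{-J}dt+X^{-20}.
\]

Now $1-\chi_c(\varpi)^3$ is the indicator of $\varpi\mid c$. Thus $\nu(\chi_c)\ge0$ always, and $\nu(\chi_\pi)=1$ when $\N\pi\ge X$. Hence
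\[
\langle|\sA_t\sB|^2\rangle\ll\frac{\log X}X\sum_{c\equiv1\ (9)}W\Big(\frac{\N c}X\Big)\nu(\chi_c)|\sB(\chi_c)|^2|\sA_t(\chi_c)|^2,
\]
with a constant depending only on $W$. The function $\nu|\sB|^2$ is a linear combination of the functions $\chi\mapsto\chi(\ell)$ with $\N\ell\le X^{O(\eta)}$, and its coefficients have total size $X^{O(\eta)}$. Apply Lemma \ref{twisted} to each term. For small $\eta$ the errors total $o((1+|t|)^C)$, and integration over $t$ gives the proposition.
\end{proof}

\section{PROOF OF PROPOSITION \ref{third}}

We adapt the recursion used by Heath-Brown \cite{HB95} for real characters. Call $\sigma\ge1$ \emph{admissible} if for each $\eps>0$ there is $C$ such that
\[
\sum_\chi|L(\half+it,\chi)|^2\ll Q^{\sigma+\eps}(1+|t|)^C,
\]
where $\chi$ runs over the primitive cubic Dirichlet characters of conductor at most $Q$. The convexity bound shows that $3/2$ is admissible. We prove that if $\sigma$ is admissible, then so is $2-1/\sigma$. The iterates tend to $1$, so this suffices.

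In this section $a,b,d,e,m$ are positive integers. For $3\nmid m$, let $\chi_m$ be the symbol of the primary associate of $m$. If $0\ne h\in\OO$, then $\theta_h(m)=\chi_m(h)$ is a Dirichlet character modulo $9\N h$ of order dividing $3$. On the integers prime to $3$, each primitive cubic character of conductor at most $Q$ equals some $\theta_{\omega^in}$ with $\N n\le Q$. For smooth $w$ supported in $[\frac12,2]$, put
\[
S_h(Y,d)=Y^{-1/2}\sum_{(m,3d)=1}\mu^2(m)\theta_h(m)w(m/Y).
\]
The bounds below depend polynomially on finitely many derivatives of $w$, and we suppress this dependence. We claim that
\begin{equation}\label{allh}
\sum_{\substack{0<\N h\le H\\ \theta_h\text{ principal}}}1\ll H^{1/2+\eps},\qquad\sum_{\substack{0<\N h\le H\\ \theta_h\text{ not principal}}}|S_h(Y,d)|^2\ll d^\eps H^{\sigma+\eps}.
\end{equation}

Write $h=h_0n$, where $n$ is primary, $\N n$ is square free and prime to $\N h_0$, and $\N h_0$ is square full away from $3$. If $\theta_h$ is principal then $n=1$, which gives the first bound.

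Otherwise let $\chi$ be the primitive character inducing $\theta_h$. For fixed $h_0$ it determines $n$, and its conductor is at most $9H\,\mathrm{rad}(\N h_0)/\N h_0$. The Dirichlet series attached to $S_h$ is $L(s,\chi)/L(2s,\ov\chi)$, apart from the Euler factors at $3d\N h$. As $\chi$ is not real, $1/L(2s,\ov\chi)\ll(\N h\,|s|)^\eps$ for $\Re s\ge\frac12$. Apply Mellin inversion on $\Re s=\frac12$ and the admissibility of $\sigma$. Since $\sum_{\N h_0\le H}\mathrm{rad}(\N h_0)/\N h_0\ll H^\eps$, the second bound follows.

Now apply the approximate functional equation to $L(\frac12+it,\chi)$. Subdivide it smoothly, and separate the conductor by Mellin inversion. Write the variable of summation as $3^jm'^2m$, with $m$ square free and $3\nmid mm'$. By Minkowski's inequality, it suffices to bound $\sum_{\N h\le Q}|S_h(Y,1)|^2$ for $Y\le(Q(1+|t|))^{1/2+\eps}$.

Let $Q'=Q^{2-1/\sigma}\ge Q$ and $w_1(x)=e^{1-x}$. Our sum is at most $\sum_{h\in\OO}w_1(\N h/Q')|S_h(Y,1)|^2$. Open the square, and write the two variables as $da$ and $db$ with $(a,b)=1$. Remove the condition $(h,d)=1$ by summing over primary $n\mid d$, and apply \eqref{poisson} modulo $ab$. The Fourier transform of $\chi_a\ov\chi_b$ is $ab\,\ov\chi_a\chi_b$, because $\gamma=1$ at square free rational integers. The zero frequency occurs only for $a=b=1$ and contributes $O(Q')$. Since $\chi_a(n)=\ov\chi_a(\bar n)$, the other frequencies contribute
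\[
\frac{Q'}Y\sum_d\sum_{n\mid d}\frac{\mu(n)}{\N n}\sum_{\substack{h\ne0\\ \bar n\mid h}}\sum_{a,b}\frac{\mu^2(3dab)}{ab}\,\ov\theta_h(a)\theta_h(b)\,w\Big(\frac{da}Y\Big)\ov w\Big(\frac{db}Y\Big)\check w_1\Big(\frac{Q'\N h}{\N n^2a^2b^2}\Big).
\]
Here $\mu^2(3dab)$ is taken in $\ZZ$. Put $H=\N n^2Y^4/(d^4Q')$. By \eqref{allh}, the terms with $\theta_h$ principal are
\[
\ll\frac{Q'}Y\sum_{d\ll Y}\sum_{n\mid d}\frac{H^{1/2+\eps}}{\N n}\ll Y^{1+\eps}Q'^{1/2}.
\]

In the other terms, remove the condition $(a,b)=1$ by summing over $e\mid(a,b)$. Separate the variables in $\check w_1$ by Mellin inversion on the line $\sigma+2\eps$. The sum over $a,b$ becomes $O(d/(eY))$ times a product of two sums of the shape $S_h(Y/(de),de)$, weighted by $(H/\N h)^{\sigma+2\eps}$. By Cauchy's inequality, \eqref{allh} and $\N n\le d^2$, these terms are
\[
\ll Y^\eps\frac{Q'}{Y^2}\sum_{d,e\ll Y}\sum_{n\mid d}\frac{d\,H^\sigma}{e\,\N n}
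=Y^{4\sigma-2+\eps}Q'^{1-\sigma}\sum_{d,e\ll Y}\sum_{n\mid d}\frac1{de}\Big(\frac{\N n}{d^2}\Big)^{2\sigma-1}\ll Y^{4\sigma-2+\eps}Q'^{1-\sigma}.
\]
Altogether we obtain
\[
Q^\eps(1+|t|)^C\big(Q'+(QQ')^{1/2}+Q^{2\sigma-1}Q'^{1-\sigma}\big)\ll Q^{2-1/\sigma+\eps}(1+|t|)^C .
\]
Thus $2-1/\sigma$ is admissible. \qed

\end{document}
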